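\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,parskip}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[The essential singularity of the Ising model]{The essential singularity of the Ising model along the whole coexistence line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
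We show that the pressure of the Ising model on $\Z^d$, $d\geq 2$, has no analytic continuation through any point of the coexistence line. Its expansion in the field diverges at the rate predicted by droplet theory at every subcritical temperature if $d=2$, and outside a set of temperatures of Hausdorff dimension zero if $d\geq 3$. The proof rests on potential theory in the temperature variable, a coarse grained contour expansion and Isakov's low temperature theorem.
\end{abstract}

\maketitle

\section{Introduction and statement}

An old question about first order phase transitions is whether a pure phase can be followed analytically past the point where it ceases to be stable. In the theory of van der Waals it can, and the continuation describes a metastable state. Andreev \cite{An}, Fisher \cite{Fi} and Langer \cite{La} predicted that for short range forces it cannot, because rare large droplets of the other phase produce an essential singularity. For the Ising model this was proved by Isakov \cite{Is} in 1984, but only at very low temperature.

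Here is the setting. For $d\geq 2$, the pressure of the nearest neighbour Ising model is
\[
P(\beta,h)=\lim_{Q\uparrow\Z^d}\frac1{|Q|}\log\sum_{\sigma\in\{\pm1\}^Q}\exp\Big(\beta\sum_{xy\subset Q}\sigma_x\sigma_y+h\sum_{x\in Q}\sigma_x\Big),
\]
where $Q$ runs over cubes and $xy$ over edges. It is even in $h$ and analytic for $h>0$. Its right derivative at $h=0$ is the spontaneous magnetisation, which is positive when $\beta$ exceeds a critical value $\beta_c$. The \emph{coexistence line} is $\{\beta>\beta_c,\ h=0\}$. Recall that a \emph{polar} subset of $\C$ is a set of zero logarithmic capacity. Borel polar sets have Hausdorff dimension zero.

Our main result reads as follows.

\begin{thm}\label{main}
Let $d\geq2$.
\begin{enumerate}
\item For every $\beta>\beta_c$ there is an asymptotic expansion
\[ P(\beta,h)\sim\sum_{n\geq0}a_n(\beta)h^n\qquad(h\downarrow0). \]
Every compact interval in $(\beta_c,\infty)$ has a connected complex neighbourhood to which all the $a_n$, $n\geq1$, extend holomorphically, with
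\[ |a_n(\beta)|\leq C^n\,(n!)^{1/(d-1)}. \]
\item There is a Borel polar set $E$ such that for all $\beta\in(\beta_c,\infty)\setminus E$,
\begin{equation}\label{lower}
\limsup_{n\to\infty}\left(\frac{|a_n(\beta)|}{(n!)^{1/(d-1)}}\right)^{1/n}>0 .
\end{equation}
\item If $d=2$, then \eqref{lower} holds for every $\beta>\beta_c$.
\end{enumerate}
\end{thm}

The first statement is an upper bound, and the other two say that it is attained. The exponent $1/(d-1)$ is the one given by the droplet picture. Since a convergent power series violates \eqref{lower}, and since $E$ contains no interval, we obtain the following.

\begin{cor}\label{boundary}
Let $d\geq2$ and $\beta_0>\beta_c$. No function holomorphic near $(\beta_0,0)\in\C^2$ agrees with $P$ at the real points with $h>0$. If $d=2$, or if $\beta_0\notin E$, then even the single isotherm $h\mapsto P(\beta_0,h)$, $h>0$, has no analytic continuation through $h=0$.
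\end{cor}

Thus the whole coexistence line is a natural boundary in every dimension. For $d\geq3$ we expect that $E$ can be taken empty, but we do not prove this.

Isakov's theorem was extended by Friedli and Pfister to two-phase Pirogov--Sinai models \cite{FP1} and to Kac potentials \cite{FP2}, again at low temperature. We know of no earlier proof of the singularity for the Ising model outside that perturbative range. Kunz and Souillard \cite{KS} treated the analogous question for percolation, where the relevant series has positive terms. In the plane, Schonmann and Shlosman \cite{SS} described metastable states at all subcritical temperatures as $C^\infty$ continuations of the equilibrium states. Analyticity in the temperature has been studied by Ott \cite{Ott} in the one phase region, by Georgakopoulos and Panagiotis \cite{GP} for percolation, and by D'Alimonte and Gassmann \cite{DG}, who deal with the spontaneous magnetisation $a_1$ up to $\beta_c$. What we need in part (1) is a neighbourhood independent of $n$ together with the exact power of $n!$.

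The strategy for part (2) comes from the work of Bandtlow and Naud \cite{BN} on Ruelle eigenvalues. One joins the system to a model whose rate of growth is known, proves the matching upper bound on a complex neighbourhood of the path, and concludes by subharmonicity that the rate can drop only on a polar set. Related arguments are due to Christiansen \cite{Ch} and P\'erez-Marco \cite{PM}. Here the path is the coexistence line, and Isakov's regime plays the part of the Blaschke products of \cite{BN}.

We proceed as follows. Section~\ref{sec:coding} expresses the plus phase, at any $\beta>\beta_c$, in terms of independent variables. Section~\ref{sec:contours} turns this into a contour expansion for complex temperature and field, which gives the upper bound. In Section~\ref{sec:droplets} we treat the two cases in which droplets can be seen directly: low temperature, where we quote Isakov, and the plane. Section~\ref{sec:potential} contains the potential theory, and the last section puts the pieces together.

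\section{A local coding of the plus phase}\label{sec:coding}

In this section we fix $\beta_0>\beta_c$ and construct the plus phase from independent variables, in such a way that all long range dependence is carried by rare contours. The use of Glauber dynamics for this purpose follows \cite{HS,Ott}. Assigning signs to clusters relative to a parent cluster is an idea from \cite{RS}.

We first fix notation. Distances and diameters refer to the supremum norm. Let $k$ be a large integer. We speak of \emph{vertices} of the original lattice and of \emph{sites} of the coarse lattice. To a site $v\in\Z^d$ we attach a \emph{cell} and two boxes,
\[
Q_v=kv+\{0,\dots,k-1\}^d,\qquad B_v=\bigcup_{|u-v|\leq2}Q_u,\qquad B_v^+=\bigcup_{|u-v|\leq4}Q_u .
\]
Sites at distance $1$ are adjacent, and the words \emph{connected} and \emph{component} refer to this adjacency. At most $C^m$ connected sets of size $m$ contain a given site.

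Let $\Gamma$ be a finite connected set of sites. We write $\partial\Gamma$ for the set of sites at distance $1$ from $\Gamma$. The finite components of its complement are its \emph{holes}, and $\overline\Gamma$ is the union of $\Gamma$ and its holes. For each component $D$ of the complement, $\partial\Gamma\cap D$ is connected \cite{Ti}. Since $\Gamma$ and $\overline\Gamma$ have the same projections on the coordinate hyperplanes, the Loomis--Whitney inequality gives
\begin{equation}\label{iso}
|\overline\Gamma|\leq|\Gamma|^{d/(d-1)}.
\end{equation}

Let $p=1-e^{-2\beta_0}$. We denote by $\phi^1_\Delta$ and $\phi^0_\Delta$ the wired and free random cluster measures with parameters $(p,2)$ on the edges of a box $\Delta$, and by $\phi$ the infinite volume wired measure; see \cite{Gr}. Take $\omega$ with law $\phi$, give its infinite clusters the sign $+1$, and give its finite clusters independent uniform signs. The resulting spins $\sigma$ have the law of the plus phase. Given $\sigma$, the edges $xy$ are independent and open with probability $p\one\{\sigma_x=\sigma_y\}$.

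We call $B_v$ \emph{regular} if each of its cells contains an open path of diameter at least $k/2$, and the restriction of $\omega$ to $B_v$ has only one cluster of diameter at least $k/2$. This is the \emph{big cluster} of $B_v$. Adjacent regular boxes have intersecting big clusters. Let $\Delta_n(e)$ be the box of radius $n$ around the smaller endpoint of the edge $e$, in lexicographic order. We rely on two known facts.

\begin{thm}\label{input}
There are $C,c>0$ such that for all $n$, $k$, $e$ and $v$,
\[
\phi^1_{\Delta_n(e)}(\omega_e=1)-\phi^0_{\Delta_n(e)}(\omega_e=1)\leq Ce^{-cn},\qquad \phi(B_v\text{ is not regular})\leq Ce^{-ck}.
\]
\end{thm}

For $d\geq3$ the first bound is due to Duminil-Copin, Goswami and Raoufi \cite{DGR}. The second is Pisztora's coarse graining estimate \cite{Pi}, valid for all $\beta_0>\beta_c$ by Bodineau's theorem \cite{Bo}. For $d=2$ both follow by planar duality from exponential decay in the subcritical phase \cite{DRT}; see also \cite{CM}.

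Let $W_\Gamma$ consist of the edges that meet a cell of $\Gamma$ or lie in a box $B_u$ with $u\in\partial\Gamma$.

\begin{lem}\label{reroute}
Suppose that $B_u$ is regular for all $u\in\partial\Gamma$. If two vertices in cells of $\Gamma\cup\partial\Gamma$ are joined by an open path, then they are joined by an open path in $W_\Gamma$.
\end{lem}

\begin{proof}
Consider an excursion of the path outside these cells, from $x\in Q_u$ to $x'\in Q_{u'}$. Both $u$ and $u'$ lie in $\partial\Gamma\cap D$, for the same component $D$ of the complement of $\Gamma$. If the excursion stays in $B_u$ or in $B_{u'}$, we keep it. Otherwise $x$ and $x'$ belong to the big clusters of these boxes. As $\partial\Gamma\cap D$ is connected, we can join them through a chain of big clusters.
\end{proof}

We now introduce the dynamics. For each edge $e$ and integer $t\leq0$, let $\xi_{e,t}$ and $\xi'_{e,t}$ be uniform on $[0,1]$, all independent. In \emph{sweep} $t$ the edges of a box $\Delta$ are updated in increasing order of $\xi'_{e,t}$. If the endpoints of $e$ are joined by an open path avoiding $e$, then $e$ is made open exactly when $\xi_{e,t}\leq p$. Otherwise it is made open exactly when $\xi_{e,t}\leq p/(2-p)$.

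The edges outside $\Delta$ are kept all open or all closed, and then each update preserves $\phi^1_\Delta$ or $\phi^0_\Delta$ respectively. The \emph{upper chain} in $\Delta$ has open exterior and starts all open. The \emph{lower chain} has closed exterior and starts all closed. The updates are monotone, so these two chains enclose every chain in a larger box that uses the same variables. In particular they enclose the stationary wired chain in such a box, which is a function of $\xi,\xi'$ by coupling from the past.

Let $\delta_n$ be the probability that the upper and lower chains in $\Delta_n(e)$ differ at $e$ after $n$ sweeps, maximised over $e$. The next lemma is an argument of Martinelli and Olivieri \cite{MO}; compare \cite{HS}.

\begin{lem}\label{MOlem}
We have $\delta_n=O(n^{-a})$ for every $a$.
\end{lem}

\begin{proof}
By monotonicity and Theorem~\ref{input}, $\delta_n$ decreases to $0$. Let $m\leq n$. In $\Delta_{2n}(e)$, run the upper and lower chains for $2n$ sweeps, together with the stationary wired chain $\omega'$. Let $A$ be the event that the first two agree on $\Delta_m(e)$ after $n$ sweeps. Then $\Pb(A^c)\leq Cm^d\delta_n$. Restarting the extreme chains at that time, we see that a final disagreement at $e$ together with $A^c$ has probability at most $Cm^d\delta_n^2$.

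At the same time, start two chains $\omega^+\geq\omega^-$ in $\Delta_m(e)$ from $\omega'$, with open and closed exterior. On $A$ they enclose the original chains. The law of $\omega'$ on $\Delta_m(e)$ lies between $\phi^0_{\Delta_m(e)}$ and $\phi^1_{\Delta_m(e)}$. So the law of $\omega^+$ stays below the latter and that of $\omega^-$ stays above the former, and $\Pb(\omega^+_e\neq\omega^-_e)\leq Ce^{-cm}$. Thus $\delta_{2n}\leq Cm^d\delta_n^2+Ce^{-cm}$. The choice $m=\min(n,\lceil\delta_n^{-1/(2d)}\rceil)$ gives $\delta_{2n}\leq C\delta_n^{3/2}+Ce^{-cn}$, which implies the claim.
\end{proof}

\begin{defi}
For $j\leq0$, \emph{layer} $j$ consists of the sweeps $(j-1)k<t\leq jk$. Start the upper and lower chains in $B_v^+$ at time $(j-2)k$. The space-time site $(v,j)$ is \emph{good} if, at the start of layer $j$ and after each update in it, the two chains agree on $B_v$ and make $B_v$ regular. Otherwise it is \emph{bad}.
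\end{defi}

There are $O(k^{d+1})$ updates to consider. By Lemma~\ref{MOlem}, Theorem~\ref{input} and comparison with the stationary chain in a very large box, the probability of being bad tends to $0$ as $k\to\infty$. The states of sites at mutual distance greater than $8$ are independent. Hence, given $\eps>0$, we can choose $k$ so that for every finite space-time set $\cK$,
\begin{equation}\label{peierls}
\Pb(\text{all sites of }\cK\text{ are bad})\leq\eps^{|\cK|}.
\end{equation}
We shall take $\eps$ small in terms of $d$ only. Put $\cB=\{v:(v,0)\text{ is bad}\}$, and call the sites of $\cB$ bad and the other sites of $\Z^d$ good. By \eqref{peierls} and \eqref{iso}, almost surely all bad space-time components are finite, and each site lies in holes of only finitely many components of $\cB$.

\begin{lem}\label{determine}
Let $\cK$ be a bad space-time component and $(v,j)\in\cK$. During layer $j$, the stationary wired chain in any sufficiently large box is given, on the edges meeting $Q_v$, by a fixed function of the variables $\xi,\xi'$ within distance $5$ of $\cK$.
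\end{lem}

\begin{proof}
If $(u,j)$ is good, the chain on $B_u$ during layer $j$ is determined by the variables within distance $4$ of $(u,j)$. We argue by induction on the layers of $\cK$, starting from the earliest. Let $\Gamma$ be a component of the slice of $\cK$ in layer $j$. For $v\in\Gamma$, the site $(v,j-1)$ is good or belongs to $\cK$, so the initial states of the edges meeting $Q_v$ are known. The sites $(u,j)$ with $u\in\partial\Gamma$ are good, so the edges in their boxes are known throughout the layer. When any other edge $e\in W_\Gamma$ is updated, closing $e$ does not affect the regularity of these boxes. By Lemma~\ref{reroute}, the outcome of the update is determined by $\xi_{e,t}$ and the current configuration on $W_\Gamma$.
\end{proof}

In particular the configurations at time $0$ converge as the box grows. Their limit $\omega$ has law $\phi$, and $B_v$ is regular for every good $v$.

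Next we construct the spins. For good $v$, let $G_v$ be the cluster of $\omega$ containing the big cluster of $B_v$. Regularity implies:
\begin{equation}\label{star}
\text{a cluster of diameter at least $k/2$ that meets a good cell $Q_v$ is $G_v$.}
\end{equation}
Let $\Gamma$ be a component of $\cB$ and $D$ a component of its complement. Then $G_u$ is the same cluster $G_{\Gamma,D}$ for all $u\in\partial\Gamma\cap D$. We write $G_\Gamma$ for it when $D$ is unbounded, and we put $G_v=G_\Gamma$ for $v\in\Gamma$.

For a finite cluster $\cC$, let $x(\cC)$ be its lexicographically first vertex. If $x(\cC)\in Q_v$, we call $G_v$ the \emph{parent} of $\cC$. For every $v$, the cluster $G_v$ contains a vertex that precedes all of $Q_v$, so no cluster is its own parent.

\begin{lem}\label{spins}
Let $(\eta_x)$ be signs attached to the vertices. There is a unique assignment of signs to clusters such that $\sigma(\cC)=1$ for infinite $\cC$, and $\sigma(\cC)=\eta_{x(\cC)}\sigma(\cC')$ for finite $\cC$ with parent $\cC'$. Put $s_v=\sigma(G_v)$, and let $F_\Gamma$ be the union of the holes $D$ of $\Gamma$ with $\sigma(G_{\Gamma,D})\neq\sigma(G_\Gamma)$. Then
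\begin{equation}\label{phase}
s_v=\prod_{\Gamma}(-1)^{\one\{v\in F_\Gamma\}},
\end{equation}
the product being over the components of $\cB$. Moreover, if $G_{\Gamma,D}\neq G_\Gamma$, then $G_{\Gamma,D}$ is finite and its first vertex lies in a cell of $\Gamma$.
\end{lem}

\begin{proof}
Let $\cC$ be a finite cluster of diameter at least $k/2$. It is not its own parent. So by \eqref{star}, $x(\cC)$ lies in a cell of some component $\Gamma'$ of $\cB$, and $\cC\neq G_{\Gamma'}$. By \eqref{star} again, $\cC$ is confined to the cells of $\overline{\Gamma'}$.

Apply this to $\cC=G_v$, when that cluster is finite. It meets $Q_v$ if $v$ is good. If $v$ is bad, it meets a good cell adjacent to the component of $v$, and that component is not $\Gamma'$. In both cases $v$ lies in a hole of $\Gamma'$. Successive finite ancestors therefore correspond to strictly nested components, so every line of ancestors reaches an infinite cluster. This gives the existence and uniqueness of $\sigma$.

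Suppose that $\cC=G_{\Gamma,D}\neq G_\Gamma$. By \eqref{star} it is confined to the cells of $\overline\Gamma$, so it is finite and $\Gamma'\subset\overline\Gamma$. It also meets a cell of $\partial\Gamma$. If $\Gamma'\neq\Gamma$, each of these two components would lie in a hole of the other, which is impossible.

Finally, the two sides of \eqref{phase} change by the same factor between adjacent sites. Both equal $1$ at a site lying in no hole, and such sites exist.
\end{proof}

Let the $\eta_x$ be independent uniform signs, independent of $\xi,\xi'$. Given $\xi,\xi'$, the finite clusters then receive independent uniform signs, so $\sigma$ has the law of the plus phase. We also need a truncated version. Given $N\geq1$, call a component of $\cB$ \emph{large} if it has more than $N$ sites. Let $\sigma^N$ be obtained by replacing $\eta_x$ by $1$ in the cells of all large components. For this version $F_\Gamma=\emptyset$ whenever $\Gamma$ is large.

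Let $U_v$ collect the signs $\eta_x$ with $x\in Q_v$, and all the variables $\xi_{e,t},\xi'_{e,t}$ for which the smaller endpoint of $e$ is in $Q_v$. The $U_v$ are independent and identically distributed. Let $\cK_v$ be the union of the bad space-time components that contain a site $(u,0)$ with $|u-v|\leq1$. Let $S_v\subset\Z^d$ be the set of sites within distance $5$ of $v$ or of the projection of $\cK_v$. This set is finite and connected.

\begin{lem}\label{local}
For each $S$, the event $\{S_v=S\}$ depends only on $(U_u)_{u\in S}$. On this event, so do the following quantities, both for $\sigma$ and for $\sigma^N$: the states of the edges meeting $Q_v$; the products $s_v\sigma_x$ for $x\in Q_v$; and, for each component $\Gamma$ of $\cB$ within distance $1$ of $v$, the sets $\Gamma$ and $F_\Gamma$.
\end{lem}

\begin{proof}
The event $\{\cK_v=\cK\}$ involves only sites within distance $1$ of $\cK\cup\{(v,0)\}$. On it, Lemma~\ref{determine} determines $\omega$ on the edges meeting $Q_u$ for $|u-v|\leq1$, and on $W_\Gamma$ for the components $\Gamma$ in question. By Lemma~\ref{reroute} we can decide whether $G_{\Gamma,D}=G_\Gamma$, and if not we can find the first vertex of $G_{\Gamma,D}$ in the cells of $\Gamma$. By Lemma~\ref{spins} this determines $F_\Gamma$, and hence $s_us_v$ for $|u-v|\leq1$.

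Let $\cC$ be the cluster of $x\in Q_v$. If its diameter is less than $k/2$, then $x(\cC)\in Q_u$ with $|u-v|\leq1$, and $s_v\sigma_x=\eta_{x(\cC)}s_us_v$. Suppose that its diameter is at least $k/2$. If $v$ is good, then $s_v\sigma_x=1$. If $v\in\Gamma$, there are two cases. Either $\cC$ is one of the $G_{\Gamma,D}$, and $s_v\sigma_x$ is read off from $F_\Gamma$. Or $\cC$ is confined to the cells of $\Gamma$, and $s_v\sigma_x=\eta_{x(\cC)}$.
\end{proof}

\section{Contour models and upper bounds at complex temperature}\label{sec:contours}

We now perturb the temperature and the field. The truncated spins lead to contour models which are holomorphic in a fixed disc of temperatures, and in a disc of fields that shrinks with $N$. Letting $N$ grow will give the upper bound.

Let $\Lambda$ be a cube of sites with $|\Lambda|>N^{d/(d-1)}$, and let $Q_\Lambda$ be the union of its cells. Let $o_v$ be the number of open edges whose smaller endpoint is in $Q_v$. Write $n_\Lambda$ for the number of large components meeting $\Lambda$. For $\iota\in\{0,1\}$ and complex $\zeta,h$, put
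\[
Z^{N,\iota}_\Lambda(\zeta,h)=\E\Big[\iota^{\,n_\Lambda}\exp\Big(\zeta\sum_{v\in\Lambda}o_v+h\sum_{x\in Q_\Lambda}\sigma^N_x\Big)\Big],\qquad 0^0=1 .
\]

\begin{defi}
A \emph{contour} is a pair $(S,F)$, where the \emph{support} $S$ is finite and connected and $F$ is a union of holes of $S$. A finite family of contours is \emph{compatible} if the supports are at mutual distance at least $2$. The partition function of a system of weights $\rho_{S,F}(\zeta,h)$ is
\begin{equation}\label{contourZ}
Z(\rho)=\sum_{\text{compatible}}\ \prod_i\rho_{S_i,F_i}(\zeta,\alpha_ih),\qquad \alpha_i=(-1)^{\#\{j\,:\,S_i\subset F_j\}}.
\end{equation}
Given $r_0>0$ and $K\geq1$, the system is \emph{$(\tau,K)$-admissible} if the weights are holomorphic for $|\zeta|,|h|<r_0$, vanish unless $|F|\leq K|S|$, and satisfy
\[ \sum_F|\rho_{S,F}(\zeta,h)|\leq e^{-\tau|S|}. \]
\end{defi}

\begin{lem}\label{represent}
Given $\tau$, we can choose $k$ and then $r_0$, independently of $N$, $\iota$ and $\Lambda$, so that $Z^{N,\iota}_\Lambda$ is the partition function of a $(\tau,N^{1/(d-1)})$-admissible system. Its weights are real for real $\zeta,h$, and vanish unless $S$ meets $\Lambda$. For $S\subset\Lambda$ they agree with a translation invariant admissible system $\rho^{N,\iota}$. The weights $\rho^{N,\iota}_{S,F}$ are the same for both values of $\iota$ and all $N\geq|S|$.
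\end{lem}

\begin{proof}
All signs in this proof refer to $\sigma^N$. Put $b_v=s_v\sum_{x\in Q_v}\sigma_x^N$ and
\[ g_v(s)=\exp(\zeta o_v+hsb_v)-1\qquad(s=\pm1). \]
Choose $r_0$ so that $|g_v|\leq\eps$. Let $\cG$ be the set of components of $\cB$ that meet $\Lambda$. For $\cH\subset\cG$, let $s_v^\cH$ be the product \eqref{phase} restricted to $\cH$. A component that is not large cannot contain $\Lambda$ in a hole, by \eqref{iso}, so $s_v=s_v^\cG$ on $\Lambda$. Put $t_\Gamma=\iota$ if $\Gamma$ is large and $t_\Gamma=1$ otherwise. The integrand of $Z^{N,\iota}_\Lambda$ equals
\begin{equation}\label{moebius}
\sum_{A,\cH,\cH'}(-1)^{|\cH'|}\prod_{\Gamma\in\cH}t_\Gamma\prod_{v\in A}g_v(s_v^\cH),
\end{equation}
where $A\subset\Lambda$ and $\cH,\cH'$ are disjoint subsets of $\cG$. Indeed, the sum over $\cH'$ vanishes unless $\cH=\cG$.

Define the support of a triple $(A,\cH,\cH')$ as the union of the $S_v$, over all $v$ in $A$ or in a member of $\cH\cup\cH'$. When the support $S$ is connected, let $F$ be the set of sites outside $S$ that belong to an odd number of the $F_\Gamma$, $\Gamma\in\cH$. It is a union of holes of $S$. By \eqref{iso},
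\[ |F|\leq\sum_{\Gamma\in\cH,\ |\Gamma|\leq N}|\Gamma|^{d/(d-1)}\leq N^{1/(d-1)}|S| . \]
Let $\rho_{S,F}$ be the expectation of the sum of the terms in \eqref{moebius} with these values of $S$ and $F$. By Lemma~\ref{local}, this sum depends only on $(U_u)_{u\in S}$.

A general triple splits uniquely into triples whose supports $S_i$ are the components of its support. On $S_i$, the other triples multiply $s_v^\cH$ by the constant $\alpha_i$, which amounts to replacing $h$ by $\alpha_ih$. Independence now gives \eqref{contourZ}.

It remains to bound the weights. A triple with support $S$ is specified by three subsets of $S$, namely $A$, $\bigcup\cH$ and $\bigcup\cH'$. Let $\cK$ be the union of the corresponding $\cK_v$. Then $|A|+|\cK|\geq11^{-d}|S|$. Since $\cK\cup(S\times\{0\})$ is connected, there are at most $C^{|S|+m}$ possible sets $\cK$ of size $m$, where $C=C(d)$. By \eqref{peierls},
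\[
\sum_F|\rho_{S,F}|\leq8^{|S|}\max_{a\geq0}\sum_{m\geq11^{-d}|S|-a}C^{|S|+m}\eps^{a+m}\leq e^{-\tau|S|}
\]
if $\eps$ is small. This also justifies the rearrangements. The remaining assertions follow from the definition, because a triple with $|S|\leq N$ involves no large component.
\end{proof}

The next lemma is a form of the Pirogov--Sinai argument; see \cite[Chapter~7]{FV}.

\begin{lem}\label{PS}
There is $\tau=\tau(d)$ with the following property. For each $(\tau,K)$-admissible system there are functions $\Phi(X)$, indexed by finite connected sets and holomorphic for $|\zeta|<r_0$, $|h|<r_0/(4K)$, such that for every site $v$,
\begin{equation}\label{KP}
\sum_{X\ni v}|\Phi(X)|e^{|X|}\leq1 .
\end{equation}
The function $\Phi(X)$ depends only on the weights of contours supported in $\overline X$. If all supports of nonzero weight meet a fixed finite set, then $Z(\rho)=\exp\sum_X\Phi(X)$.

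For a translation invariant system put $f(\rho)=\sum_{X\ni0}\Phi(X)/|X|$. If two such systems are $(\tau+3,K)$-admissible and agree for $|S|\leq N$, then
\begin{equation}\label{compare}
|f(\rho)-f(\rho')|\leq2e^{-N}.
\end{equation}
\end{lem}

\begin{proof}
We omit $\zeta$ from the notation. For a hole $D$, let $Z_D(h)$ be the sum \eqref{contourZ} over supports at distance at least $2$ from the complement of $D$. Define
\[
w_S(h)=\sum_F\rho_{S,F}(h)\prod_{D\subset F}\frac{Z_D(-h)}{Z_D(h)},
\]
the product being over the holes of $S$ in $F$. Suppose that the denominators do not vanish. Summing first over the outermost contours and iterating, we find that $Z(\rho)$ and each $Z_D$ are sums of $\prod_iw_{S_i}(h)$ over compatible supports.

Suppose that $|w_S|\leq e^{-(\tau-1)|S|}$ with $\tau$ large. Then the Koteck\'y--Preiss theorem \cite{KP} writes such a sum as $\exp\sum_X\Phi(X)$, where $\Phi(X)$ is a holomorphic function of the $w_S$ with $S\subset X$, and \eqref{KP} holds. Consequently
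\begin{equation}\label{remove}
\begin{gathered}
\text{deleting all supports within distance $1$ of a set $S$}\\
\text{changes the logarithm of the sum by at most $2\cdot3^d|S|$.}
\end{gathered}
\end{equation}

Put $L=2/r_0$. We prove by induction on $|\overline S|$ that
\begin{equation}\label{induct}
|w_S|\leq e^{-(\tau-1)|S|},\qquad|\partial_hw_S|\leq Le^{-(\tau-3)|S|}.
\end{equation}
Assume this for the supports in a hole $D$. Then $Z_D\neq0$, and by \eqref{remove},
\begin{equation}\label{deriv}
|\partial_h\log Z_D|\leq\sum_{S'\subset D}|\partial_hw_{S'}|\,e^{2\cdot3^d|S'|}\leq L|D|
\end{equation}
if $\tau$ is large. So the product in the definition of $w_S$ has modulus at most $e^{2L|h||F|}\leq e^{|S|}$. This gives the first bound in \eqref{induct}. Cauchy's estimate gives $\sum_F|\partial_h\rho_{S,F}|\leq Le^{-\tau|S|}$, and $|F|\leq|S|^2$ by \eqref{iso}. Hence
\[ |\partial_hw_S|\leq L(1+2|S|^2)e^{-(\tau-1)|S|}, \]
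which gives the second bound.

Finally, the system $\rho+\theta(\rho'-\rho)$ is $(\tau,K)$-admissible for $|\theta|<e^N$. The corresponding $f$ is holomorphic in $\theta$ and bounded by $1$, so \eqref{compare} follows from the Schwarz lemma.
\end{proof}

We now fix $k$ and $r_0$ so that Lemma~\ref{represent} holds with $\tau(d)+3$. Put
\[ r_N=\tfrac14r_0N^{-1/(d-1)},\qquad P_N^\iota=k^{-d}f(\rho^{N,\iota}),\qquad P_N=P_N^1 . \]
These functions are holomorphic for $|\zeta|<r_0$, $|h|<r_N$. By \eqref{KP}, the sets $X$ meeting both $\Lambda$ and its complement contribute $O(|\partial\Lambda|)$. So $|Q_\Lambda|^{-1}\log Z_\Lambda^{N,\iota}\to P_N^\iota$ as $\Lambda\uparrow\Z^d$. By \eqref{compare},
\begin{equation}\label{cauchyseq}
|P_N|\leq1,\qquad|P^0_N-P_N|\leq2e^{-N},\qquad|P_{N+1}-P_N|\leq2e^{-N},
\end{equation}
wherever the functions involved are defined. For $\beta$ near $\beta_0$, define $\zeta(\beta)$ by
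\[ e^{\zeta(\beta)}=\frac{e^{2\beta}-1}{e^{2\beta_0}-1},\qquad\zeta(\beta_0)=0 . \]

\begin{lem}\label{identify}
For real $\beta$ with $|\zeta(\beta)|<r_0$, and $0\leq h<r_N$,
\[ \big|P(\beta,h)-P(\beta_0,0)+d(\beta-\beta_0)-P_N(\zeta(\beta),h)\big|\leq2e^{-N}. \]
\end{lem}

\begin{proof}
Let $\zeta=\zeta(\beta)$, and let $Z_\Lambda$ be defined like $Z_\Lambda^{N,1}$ with $\sigma$ in place of $\sigma^N$. For an edge $e=xy$ we have
\[ \E[e^{\zeta\omega_e}\mid\sigma]=e^{(\beta-\beta_0)(1+\sigma_x\sigma_y)}. \]
The Gibbs property of the plus phase therefore gives
\[ |Q_\Lambda|^{-1}\log Z_\Lambda\to P(\beta,h)-P(\beta_0,0)+d(\beta-\beta_0). \]

Now condition on $\xi,\xi'$, and put $y_\cC=h|\cC\cap Q_\Lambda|\geq0$. The average of $\exp(h\sum_{Q_\Lambda}\sigma_x)$ is a product over clusters, with factor $e^{y_\cC}$ for an infinite cluster and $\cosh y_\cC$ for a finite one. Call a finite cluster \emph{frozen} if its first vertex lies in a cell of a large component. Passing to $\sigma^N$ merges each frozen cluster with its parent, and the same formula holds for the merged classes. For $y,y'\geq0$,
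\[ 1\leq\frac{\cosh(y+y')}{\cosh y\cosh y'}\leq2,\qquad1\leq\frac{e^y}{\cosh y}\leq2 . \]
So the average is multiplied by a factor between $1$ and $2^m$, where $m$ is the number of frozen clusters meeting $Q_\Lambda$. If $n_\Lambda=0$, each of these clusters also leaves $Q_\Lambda$, so $m\leq Ck^{d-1}|\partial\Lambda|$. Hence
\[ 2^{-Ck^{d-1}|\partial\Lambda|}Z_\Lambda^{N,0}\leq Z_\Lambda\leq Z_\Lambda^{N,1}, \]
and the claim follows from \eqref{cauchyseq}.
\end{proof}

\begin{propo}\label{upper}
For real $\beta$ near $\beta_0$, the function $P(\beta,\cdot)$ has an asymptotic expansion at $0^+$. Its coefficients $a_n$, $n\geq1$, extend holomorphically to a disc centred at $\beta_0$ and independent of $n$, on which $|a_n|\leq C^n(n!)^{1/(d-1)}$.
\end{propo}

\begin{proof}
Choose the disc so that $|\zeta(\beta)|<r_0$ on it. Let $a_{n,N}(\beta)$ be the coefficient of $h^n$ in $P_N(\zeta(\beta),h)$, and set $P_0=0$ and $a_{n,0}=0$. By \eqref{cauchyseq} and Cauchy's estimate,
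\begin{equation}\label{coeff}
|a_{n,N}-a_{n,N-1}|\leq6e^{-N}r_N^{-n}.
\end{equation}
So $a_{n,N}$ converges uniformly to a holomorphic function, which for $n\geq1$ we call $a_n$. Since $N^n\leq2^nn!\,e^{N/2}$, summing \eqref{coeff} gives the stated bound.

For small $h>0$, let $N$ be the largest integer with $h\leq r_N/2$. Then $N\asymp h^{-(d-1)}$. Taylor's formula for each difference $P_j-P_{j-1}$ gives, for fixed $n$,
\[
\Big|P_N-\sum_{i<n}a_{i,N}h^i\Big|\leq12\sum_{j\leq N}e^{-j}(h/r_j)^n=O(h^n).
\]
The errors made by replacing $a_{i,N}$ by its limit, and the error in Lemma~\ref{identify}, are smaller than any power of $h$.
\end{proof}

\section{Droplets at low temperature and in the plane}\label{sec:droplets}

In two situations a lower bound can be obtained by looking at droplets directly. The first provides the reference point for our deformation.

\begin{thm}[Isakov \cite{Is}; see also \cite{FP1}]\label{isakov}
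Let $d\geq2$ and let $\beta$ be sufficiently large. Then $P(\beta,\cdot)$ has right derivatives of all orders at $0$. There is $c>0$ such that the $n$-th one has modulus at least $c^n(n!)^{d/(d-1)}$ for infinitely many $n$.
\end{thm}

These derivatives are $n!\,a_n(\beta)$, so \eqref{lower} holds for large $\beta$.

The second situation is $d=2$. We compare the cost of one droplet with the Gaussian fluctuations of the magnetisation in a finite system, a competition analysed in detail in \cite{BCK}. For the rest of this section $d=2$, $\beta=\beta_0$ and $\zeta=0$.

Let $\T=(\Z/\ell\Z)^2$ be a torus of cells, with $V=k^2\ell^2$ vertices, and put $N=\lfloor\ell/100\rfloor$. Index the variables $U_v$ by $\T$. Good sites are defined as before, and \eqref{peierls} still holds. Call a bad space-time component \emph{huge} if its projection has more than $N$ sites. Let $\Omega$ be the event that no huge component meets layer $0$. Then $\Pb(\Omega^c)\leq e^{-c\ell}$.

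A component that is not huge lies, with its neighbourhood and its holes, over a square in $\T$. The proofs of Lemmas~\ref{reroute} and~\ref{determine} apply to it unchanged, with the stationary chain on the torus in place of the wired chain. So on $\Omega$ our local rules reproduce a sample of the random cluster measure of the torus. Lift it to the plane and apply Lemma~\ref{spins} to obtain periodic spins $\sigma$.

The lift has exactly one infinite cluster. Indeed, an infinite cluster must meet the cell of a good site $u$ lying in no hole, and then equals $G_u$. Moreover $G_u$ is the same for all sites in no hole, because a path of sites enters and leaves the holes of an outermost component through that component. It follows that $\sigma$, multiplied by an independent uniform sign, agrees on $\Omega$ with a sample of the Ising measure $\mu$ of the torus. Let $M$ denote the sum of the spins over the torus.

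\begin{lem}\label{torus}
Conditionally on $\Omega$, the cumulants of $M$ satisfy
\[ \kappa_j=V\,j!\,a_j(\beta)+O(1),\qquad1\leq j\leq\ell^{4/5}, \]
uniformly as $\ell\to\infty$.
\end{lem}

\begin{proof}
Let $|h|\leq\ell^{-2}$. We expand $\E[e^{hM}\one_\Omega]$ as in \eqref{moebius}, with $\Lambda=\T$ and the following conventions. If $\Gamma$ is part of a huge component, put $t_\Gamma=0$ and $F_\Gamma=\emptyset$; otherwise put $t_\Gamma=1$. If $\cK_v$ contains a huge component, put $g_v=0$. We obtain \eqref{contourZ}, where $F$ is now a union of components of $\T\setminus S$. The weights obey the same bounds, and agree with $\rho^{N,1}$ for $|S|\leq N$.

As in \cite{BK}, call a support \emph{short} if it lies in a square of side $\ell/4$, and \emph{long} otherwise. Let $Z_{\rm sh}$ be the sum over families of short contours. These have holes as in the plane, so the proof of Lemma~\ref{PS} applies to $Z_{\rm sh}$. By the argument for \eqref{compare}, deleting the contours with $|S|>N$ changes both $\log Z_{\rm sh}$ and $VP_N$ by at most $2\ell^2e^{-N}$. After this deletion, the functions $\Phi(X)$ with $|X|\leq N$ are the same on the torus and in the plane. By \eqref{KP},
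\[ \log Z_{\rm sh}=VP_N(0,h)+O(\ell^2e^{-N}). \]

Now fix a nonempty compatible family of long contours, with total support $S^*$. No long support fits in a hole of a short one. So the sum over the short contours is a product of factors $Z_D(\pm h)$, over the components $D$ of $\T\setminus S^*$. By \eqref{deriv} and \eqref{remove}, this product has modulus at most $e^{2L+18|S^*|}|Z_{\rm sh}|$. Every long support has at least $\ell/4$ sites. Summing over the long contours therefore gives $O(e^{-c\ell})|Z_{\rm sh}|$, provided $\tau$ was chosen large enough. Thus
\[ \log\E[e^{hM}\one_\Omega]=VP_N(0,h)+O(e^{-c\ell})\qquad(|h|\leq\ell^{-2}). \]
By Cauchy's estimate and \eqref{coeff}, $\kappa_j-Vj!\,a_j=O(\ell^{Cj}e^{-c\ell})$ for $j\leq\ell^{4/5}$, and this is $O(1)$.
\end{proof}

\begin{propo}\label{plane}
If $d=2$, then \eqref{lower} holds for every $\beta>\beta_c$.
\end{propo}

\begin{proof}
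Suppose not. Then for every $\alpha>0$ there is $C_\alpha$ with $|a_j|\leq C_\alpha(\alpha j)^j$ for all $j\geq1$. Let $m=a_1>0$ be the spontaneous magnetisation, and let $n$ be an even integer with $n\sim\ell^{3/4}$.

We first bound the probability of a deviation from above. Put $y=1/(2\alpha n)$. By Lemma~\ref{torus},
\[
\sum_{j=2}^n\frac{|\kappa_j|y^j}{j!}\leq C_\alpha V\sum_{j=2}^n\Big(\frac j{2n}\Big)^j+O(1)=O(V/n^2)=o(n).
\]
The $n$-th central moment of $M$ is $n!$ times the coefficient of $h^n$ in the series $\exp\sum_{j=2}^n\kappa_jh^j/j!$. So it is at most $n!\,y^{-n}e^{o(n)}\leq(2\alpha n^2)^n$ for large $\ell$. By Markov's inequality,
\begin{equation}\label{tail}
\Pb\big(|M-\kappa_1|\geq mn^2/2\ \big|\ \Omega\big)\leq(4\alpha/m)^n .
\end{equation}

We now bound it from below. We have $\kappa_1=mV+O(1)$ and $\kappa_2=O(V)=o(n^4)$. By Chebyshev's inequality, the event $|M-mV|\leq mn^2/4$ has $\mu$-probability at least $1/3$. On this event, averaging over translates shows that some $n\times n$ square of vertices has total spin at least $mn^2/2$. For one fixed square, both events hold with probability at least $1/(3V)$. Reversing the spins in that square changes the weight of a configuration by a factor of at least $e^{-8\beta n}$. Hence
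\[ \mu\big(0\leq M\leq mV-\tfrac34mn^2\big)\geq e^{-8\beta n}/(3V). \]
Since $\Pb(\Omega^c)\leq e^{-c\ell}$ and $n=o(\ell)$, the left side of \eqref{tail} is at least $e^{-9\beta n}$ for large $\ell$. This is a contradiction if $\alpha<me^{-9\beta}/4$.
\end{proof}

This argument is confined to the plane. In dimension $d$, a droplet overcomes the Gaussian fluctuations only at a cost of order at least $\ell^{d(d-1)/(d+1)}$ in the exponent. For $d\geq3$ its probability is then far smaller than the error $e^{-c\ell}$ caused by the torus.

\section{Potential theoretic tools}\label{sec:potential}

We need three classical facts, all of which can be found in \cite[Chapter~3]{Ra}. Let $\mathcal U\subset\C$ be a connected open set. We allow the constant $-\infty$ as a subharmonic function.
\begin{enumerate}
\item If $u\not\equiv-\infty$ is subharmonic on $\mathcal U$, then $\{u=-\infty\}$ is a Borel polar set.
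\item A countable union of Borel polar sets is polar.
\item Let $(u_n)$ be subharmonic functions on $\mathcal U$ with a common upper bound, and let $u=\limsup u_n$. Then the upper semicontinuous regularisation $u^*$ is subharmonic, and $u=u^*$ outside a Borel polar set.
\end{enumerate}
They combine into the following dichotomy.

\begin{lem}\label{dichotomy}
Let $f_n$, $n\geq1$, be holomorphic on $\mathcal U$, with $|f_n|\leq C^n$. Then
\[ \{z\in\mathcal U:\ |f_n(z)|^{1/n}\to0\} \]
is either all of $\mathcal U$ or a Borel polar set.
\end{lem}

\begin{proof}
The functions $u_n=n^{-1}\log|f_n|$ are subharmonic and at most $\log C$. The set in question is the Borel set $\{u=-\infty\}$, where $u=\limsup u_n$. If it is not all of $\mathcal U$, then $u^*\not\equiv-\infty$. The set is then contained in $\{u^*=-\infty\}\cup\{u\neq u^*\}$, which is polar.
\end{proof}

\section{Proof of the main result}

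Let $J\subset(\beta_c,\infty)$ be a compact interval. Proposition~\ref{upper} attaches a disc to each point of $J$. Finitely many of these discs cover $J$, and their union $\mathcal U$ is connected. Two of the discs that meet have a connected intersection containing a real interval. On that interval the two extensions of $a_n$ agree, because an asymptotic expansion is unique. So each $a_n$, $n\geq1$, extends holomorphically to $\mathcal U$, with
\[ |a_n|\leq C^n(n!)^{1/(d-1)}. \]
This proves part (1) of Theorem~\ref{main}.

For part (2), take $J$ so large that it contains a point $\beta_*$ to which Theorem~\ref{isakov} applies. The functions
\[ f_n=a_n/(n!)^{1/(d-1)} \]
satisfy the hypothesis of Lemma~\ref{dichotomy} on $\mathcal U$, and $|f_n(\beta_*)|^{1/n}$ does not tend to zero. It is here that the exact exponent in part (1) is needed. By Lemma~\ref{dichotomy}, the points of $J$ at which \eqref{lower} fails form a Borel polar set. Exhausting $(\beta_c,\infty)$ by countably many such intervals gives the set $E$. Part (3) is Proposition~\ref{plane}.

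Finally, suppose that an isotherm continues analytically through $h=0$. Then the $a_n(\beta)$ are the Taylor coefficients of the continuation, so they grow at most exponentially and \eqref{lower} fails. A continuation in both variables near $(\beta_0,0)$ would make \eqref{lower} fail on a whole interval around $\beta_0$, and an interval is not polar. This proves Corollary~\ref{boundary}.\qed

\end{document}
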